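\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rind}{r_{\mathrm{ind}}}
\newcommand{\cut}[1]{\lVert #1\rVert_{\square}}

\title{Induced Ramsey numbers of degenerate hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that uniform hypergraphs of bounded degree, and more generally of bounded skeletal degeneracy, have polynomial induced Ramsey numbers. The exponent does not depend on the number of colours. For $d$-degenerate graphs it is $O(d)$, which improves a theorem of Fox and Sudakov and extends it beyond two colours. The proof embeds one vertex at a time into a random hypergraph, using counts which are inherited by typical links.
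\end{abstract}

\maketitle

\section{Introduction}

Ramsey's theorem has an induced form. For every $k$-uniform hypergraph, or \emph{$k$-graph}, $H$ and every $r$, there is a $k$-graph $\Gamma$ such that any $r$-colouring of the edges of $\Gamma$ contains an induced copy of $H$ whose edges all have the same colour. This was proved for graphs in~\cite{Deuber,EHP,Rodl} and for hypergraphs in~\cite{AH,NR}. The least number of vertices of such a $\Gamma$ is the \emph{induced Ramsey number} $\rind(H;r)$.

Ordinary Ramsey numbers are small when $H$ is sparse. They are linear in the number of vertices for graphs of bounded degree~\cite{CRST}, for hypergraphs of bounded degree~\cite{CFS,CFKO}, and for graphs of bounded degeneracy~\cite{Lee}. Fox, Sankar, Simkin, Tidor and Zhou~\cite{FSSTZ} proved a common generalisation: it is enough that the \emph{skeleton} of $H$, the graph of pairs which lie in an edge, has bounded degeneracy. This parameter is called the \emph{skeletal degeneracy} of $H$.

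Trotter asked whether induced Ramsey numbers of bounded-degree graphs are polynomial, and \L uczak and R\"odl~\cite{LR} proved that they are. To our knowledge the same question for hypergraphs has remained open. We answer it, in the generality of~\cite{FSSTZ}. If $H$ is a $k$-graph with $n$ vertices and skeletal degeneracy at most $d$, where $d\ge k-1$, and $n$ is large in terms of $k$, $d$ and $r$, then we show that
\[
\rind(H;r)\le n^{19k^2\binom{d}{k-1}}\,.
\]

\subsection{Induced copies in graphs, sparse graphs, and hypergraphs}

For general graphs, Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM} proved an exponential bound, and Nenadov~\cite{Nenadov} recently obtained the Erd\H os--Szekeres bound for two colours. Polynomial bounds in the off-diagonal case, where one of the two graphs is fixed, were proved in~\cite{ACFK,ZKM}.

For graphs of maximum degree $\Delta$, Conlon, Fox and Zhao~\cite{CFZ} proved $\rind(H;r)=O(n^{2\Delta+8})$. We do not improve this. For $d$-degenerate graphs the best bound we know of is due to Fox and Sudakov~\cite{FS}, who proved $\rind(H;2)\le n^{O(d\log\chi(H))}$ by an argument specific to two colours. For fixed $d$ and large $n$, we remove the logarithm and allow any number of colours.

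For hypergraphs, Conlon, Dellamonica, La Fleur, R\"odl and Schacht~\cite{CDLRS} bounded $\rind(H;r)$ in terms of the ordinary Ramsey number and the numbers of vertices and edges of $H$. Even when $H$ has bounded degree, their bound is exponential in a power of $n$.

\subsection{Related work}

Our starting point is the \emph{typically hereditary counting} of Allen, Davies and Skokan~\cite{ADS}. They embed into a sparse hypergraph one vertex at a time, and follow weighted counts of small configurations in the link of the vertices embedded so far. The link of a typical new vertex inherits these counts, and any one count is disturbed only a bounded number of times. Their version has a constant error and needs $H$ to have bounded degree. We prove a version, Lemma~\ref{lem:hered}, which has a polynomially small error and needs only a bound on the number of \emph{earlier} neighbours of each vertex. Allen and B\"ottcher~\cite{AB} use a related look-ahead argument for degenerate graphs of bounded degree in random graphs.

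Two further ingredients adapt known arguments. The first is a dense model for the colouring. We obtain it by the minimax method of Gowers~\cite{Gowers} and of Reingold, Trevisan, Tulsiani and Vadhan~\cite{RTTV}, together with sampling as in~\cite{LY} and a union bound in the spirit of Conlon and Gowers~\cite{CG}. The second is dependent random choice followed by a random greedy embedding, as in~\cite{KS,Lee,FSSTZ}. We apply dependent random choice in the dense model and not in the sparse host, where it would cost large powers of the edge density. We prove the forms of all these tools that we need.

\subsection{Organisation}

Section~\ref{sec:main} contains the definitions, the theorems and the main lemmas, and Section~\ref{sec:sketch} sketches the argument for graphs. In Section~\ref{sec:random} we verify the properties we need of the random hypergraph. Section~\ref{sec:inherit} is about inheritance of counts. In Section~\ref{sec:embed} we prove the embedding lemma and deduce the theorems. Section~\ref{sec:conc} discusses sharpness.

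\section{Main concepts and results}\label{sec:main}

Throughout we fix integers $k\ge2$, $d\ge k-1$ and $r\ge2$, and a value $\Delta\in\{1,2,\dots\}\cup\{\infty\}$. We put
\[
m:=d+1\qquad\text{and}\qquad D:=\min\Big\{\Delta,\binom{d}{k-1}\Big\}\,.
\]
Asymptotic notation refers to $n\to\infty$, and implicit constants may depend on these parameters.

\subsection{Degeneracy, faces, and weights}

Let $\cH_n$ be the family of $n$-vertex $k$-graphs with skeletal degeneracy at most $d$ and maximum degree at most $\Delta$. We always take the vertex set of $H\in\cH_n$ to be $[n]$, ordered so that each vertex $v$ has at most $d$ earlier neighbours in the skeleton. These neighbours are the \emph{parents} of $v$, and they form the set $P(v)$. A set of vertices \emph{ends} at its largest element, and $E(v)$ is the set of edges ending at $v$. A \emph{face} of $H$ is a single vertex or a non-empty subset of an edge. We use three simple bounds.
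\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} We have $|E(v)|\le D$ for every $v$.
\item\label{H2} If $|U|\le m$ and $y\notin U$, then at most $kD$ edges contain $y$ and end in $U$.
\item\label{H3} Any edge of $H[P(v)\cup\{v\}]$ meets at most $kD$ edges of $H[P(v)\cup\{v\}]$.
\end{enumerate}
Indeed, each edge of $E(v)$ consists of $v$ and $k-1$ parents of $v$. The number of edges in~\ref{H2} is at most $\Delta$, and at most $(d+1)\binom{d-1}{k-2}\le k\binom{d}{k-1}$. The $k$-graph in~\ref{H3} has at most $d+1$ vertices, so its maximum degree is at most $D$.

Our parameters are
\begin{equation}\label{eq:par}
a:=(k+1)(k+3)D\,,\quad N:=n^{5a}\,,\quad p:=n^{-(k+1)}\,,\quad \delta:=n^{-a}\,,\quad\theta:=n^{-1/(2m)}\,.
\end{equation}
Note that
\begin{equation}\label{eq:small}
p^{-(k+2)D}\delta=p^{D}\le p\qquad\text{and}\qquad\theta^{-m-1}\le n^{3/4}\,.
\end{equation}

Let $V$ be a set of $N$ vertices. The \emph{weight function} of a $k$-graph on $V$ is the function on $V^k$ which is $p^{-1}$ on the orderings of edges and $0$ elsewhere. In particular it vanishes on tuples with a repeated entry. We write $\gamma$ for the weight function of the host $\Gamma$. Since weight functions are symmetric, we may list their arguments as sets, as in $\gamma(\sigma,z)$ for a $(k-1)$-set $\sigma$. If $x$ is a map into $V$ and $e$ is a subset of its domain, then $x_e$ is the restriction of $x$ to $e$. Averages over vertices of $V$ are always uniform and independent. The \emph{cut norm} of $h\colon V^k\to\mathbb{R}$ is
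\[
\cut{h}:=\max\Big|\Ex_x\, h(x)\prod_{j=1}^k b_j(x)\Big|\,,
\]
where the maximum is over functions $b_j\colon V^k\to[0,1]$ such that $b_j$ does not depend on $x_j$. By multilinearity it is attained by $\{0,1\}$-valued functions.

\subsection{Ramsey and density results}

We write $G^{(k)}(N,p)$ for the binomial random $k$-graph on $V$. A single such host serves the whole family $\cH_n$.

\begin{theorem}\label{thm:main}
With probability $1-o(1)$, the $k$-graph $\Gamma=G^{(k)}(N,p)$ has the following property. In every $r$-colouring of its edges there is a colour such that each $H\in\cH_n$ has an induced copy in $\Gamma$ with all edges in that colour.
\end{theorem}

We have $5(k+1)(k+3)\le19k^2$, and a $k$-graph of maximum degree $\Delta$ has skeletal degeneracy at most $(k-1)\Delta$. This gives the following bounds.

\begin{corollary}\label{cor:main}
For fixed $k$, $d$, $r$ and finite $\Delta$, and all sufficiently large $n$, let $H$ be a $k$-graph with $n$ vertices.
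\begin{enumerate}[label=\textup{(\alph*)}]
\item If $H$ has skeletal degeneracy at most $d$, then $\rind(H;r)\le n^{19k^2\binom{d}{k-1}}$.
\item\label{cor:deg} If $H$ has maximum degree at most $\Delta$, then $\rind(H;r)\le n^{19k^2\Delta}$.
\item\label{cor:graph} If $k=2$ and $H$ is $d$-degenerate, then $\rind(H;r)\le n^{75d}$.
\end{enumerate}
\end{corollary}

The same proof gives a density theorem. A \emph{homomorphism} of $k$-graphs is a map of vertices which sends every edge onto an edge, and $\pi(F)$ denotes the Tur\'an density of $F$.

\begin{theorem}\label{thm:density}
Let $F$ be a fixed $k$-graph with at least one edge, and let $\xi>0$. With probability $1-o(1)$, the $k$-graph $\Gamma=G^{(k)}(N,p)$ has the following property. If $G\subseteq\Gamma$ has at least $(\pi(F)+\xi)e(\Gamma)$ edges, then each $H\in\cH_n$ with a homomorphism to $F$ has an induced copy in $\Gamma$ with all edges in $G$.
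\end{theorem}

\subsection{Pseudorandomness of the host}

We need three properties of $\Gamma$. Joint links of $(k-1)$-sets should not be too large, joint links of $(k-2)$-sets should be quasirandom graphs, and colourings should have dense models.

\begin{definition}[Good host]\label{def:good}
A $k$-graph $\Gamma$ on $V$ is \emph{good} if the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} For every set $\cS$ of at most $D$ subsets of $V$ of size $k-1$, we have $\Ex_z\prod_{\sigma\in\cS}\gamma(\sigma,z)\le2$.
\item\label{G2} For every set $\cS$ of at most $D$ subsets of $V$ of size $k-2$, and every $b\colon V\to[0,1]$, we have
\[
\Ex_z\Big|\Ex_{z'}\Big(\prod_{\sigma\in\cS}\gamma(\sigma,z,z')-1\Big)b(z')\Big|\le\delta\,.
\]
\item\label{G3} For every $r$-colouring of $\Gamma$, whose colour classes have weight functions $g_1,\dots,g_r$, there are symmetric functions $f_1,\dots,f_r\colon V^k\to[0,1]$ with $\sum_if_i=1$ and $\cut{g_i-f_i}\le\delta$ for each $i$.
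\end{enumerate}
\end{definition}

Note that~\ref{G1} implies $\Ex\gamma\le2$.

\begin{lemma}\label{lem:random}
With probability $1-o(1)$, the $k$-graph $G^{(k)}(N,p)$ is good.
\end{lemma}

\subsection{Link counts and inheritance}

Fix $H\in\cH_n$, a set $U\subseteq[n]$ with $|U|\le m$, and a function $w\colon V^U\to[0,1]$. In applications $w$ indicates the images of $U$ which we want to avoid. We measure how likely these images are once the first $t$ vertices have been embedded.

\begin{definition}[Link count]\label{def:link}
An edge $e$ of $H$ is \emph{active at time $t$} if it ends in $U\setminus[t]$ and $e\setminus U\subseteq[t]$. Given $\phi\colon[t]\to V$, let $x$ be a uniformly random extension of $\phi$ to $[t]\cup U$, and let $\iota(x)$ indicate that $x$ is injective. The \emph{link count} of $w$ is
\[
\Gamma_\phi(w):=\Ex_x\Big[\iota(x)\,w(x_U)\prod_{e\text{ active at time }t}\gamma(x_e)\Big]\,.
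\]
When $t=0$ the active edges are those of $H[U]$, and we write $\Gamma(w)$ for the link count.
\end{definition}

Let $\phi+z$ be the extension of $\phi$ which sends $t+1$ to $z$. The next lemma says that the link of a typical $z$ inherits an upper bound on the count.

\begin{lemma}[Inheritance]\label{lem:inherit}
Let $\Gamma$ be good, let $\phi\colon[t]\to V$ be injective, and suppose that $t+1\in[n]\setminus U$. Then
\[
\Ex_z\max\big\{\Gamma_{\phi+z}(w)-\Gamma_\phi(w),\,0\big\}\le m2^mp^{-(k+1)D}\delta\,.
\]
If $t+1$ is not a parent of a vertex of $U$, then the left-hand side is zero.
\end{lemma}

\begin{definition}[Spread process]\label{def:spread}
A \emph{spread process} for $H$ chooses distinct vertices $\phi(1),\phi(2),\dots$ of $V$ at random, in this order, and may halt at any step. Conditional on any history before step $v$, it satisfies
\begin{equation}\label{eq:spread}
\Pr\big[\phi(v)=z\big]\le\frac1{\theta N}\prod_{e\in E(v)}\gamma\big(\phi(e\setminus\{v\}),z\big)\qquad\text{for every }z\in V\,.
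\end{equation}
We set $w(\phi_U):=0$ if the process halts before all of $U$ is embedded.
\end{definition}

A spread process chooses each vertex from a set whose density may be as small as $\theta p^D$. Nevertheless, no power of $p$ is lost when we look at the image of a small set.

\begin{lemma}[Hereditary counting]\label{lem:hered}
If $\Gamma$ is good, then every spread process for $H$ satisfies
\[
\Ex\, w(\phi_U)\le\theta^{-m}\big(\Gamma(w)+dm^22^m\theta^{-1}p\big)\,.
\]
\end{lemma}

\subsection{The embedding lemma}

Let $F(s)$ be the blow-up of a $k$-graph $F$ in which every vertex is replaced by $s$ copies. A $k$-graph $R$ on $V$ is \emph{$(F,s,\alpha)$-rich} if a uniformly random map from the vertices of $F(s)$ to $V$ is a homomorphism to $R$ with probability at least $\alpha$.

\begin{lemma}[Embedding lemma]\label{lem:embed}
For every $k$-graph $F$ there is $s$, depending only on $F$, $k$, $d$ and $D$, such that the following holds for all $\alpha,\rho\in(0,1]$ and all sufficiently large $n$. Let $\Gamma$ be good and let $G\subseteq\Gamma$ have weight function $g$. Suppose that $f\colon V^k\to[0,1]$ is symmetric, that $\cut{g-f}\le\delta$, and that $f\ge\rho$ on the edges of an $(F,s,\alpha)$-rich $k$-graph $R$. Then each $H\in\cH_n$ with a homomorphism to $F$ has an induced copy in $\Gamma$ with all edges in $G$.
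\end{lemma}

\section{A sketch for graphs}\label{sec:sketch}

Nothing in this section is used in the proofs. Let $k=2$ and $D=d$. We replace the colouring of $\Gamma$ by a colouring of the complete graph using~\ref{G3}. In this model, Ramsey's theorem and dependent random choice give a colour, say red, and sets $A_1,\dots,A_m$ such that any $d$ vertices taken from the sets $A_j$ with $j\ne i$ have many common red neighbours in $A_i$. We properly colour $H$ with $m$ labels. We then embed each vertex at random into the corresponding set $A_i$, among the common red neighbours in $\Gamma$ of the images of its parents.

Two things can go wrong. The parents of a vertex might land on a tuple for which the model overestimates the number of common red neighbours, or a non-edge of $H$ might land on an edge of $\Gamma$. Both are events about at most $m$ vertices, and both are rare for uniformly random images. But our images are far from uniform, since each is drawn from a set of density about $p^d$. Paying a factor $p^{-d}$ per vertex would make the exponent quadratic in $d$ for the first event, and would give nothing for the second.

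We therefore follow the weighted proportion of bad images of the relevant set $U$ \emph{inside the current common neighbourhoods in $\Gamma$}. This is the link count. Embedding a parent of $U$ shrinks these neighbourhoods by a factor $p$, but typically leaves the proportion almost unchanged. Embedding a vertex of $U$ multiplies its expectation by at most $\theta^{-1}$. No other step increases it. So only boundedly many steps matter, however large the degrees of $H$ are, and a union bound over the sets $U$ finishes the proof.

For hypergraphs, the sets $A_i$ are replaced by constraints on the images of all faces of size less than $k$. Such constraints do not disturb the cut norm, so the same argument applies.

\section{Random hypergraphs are good}\label{sec:random}

We use Hoeffding's inequality~\cite{Hoeffding}: if $X$ is a sum of independent random variables, the $j$th of which lies in an interval of length $c_j$, then $\Pr[|X-\Ex X|\ge\lambda]\le2\exp(-2\lambda^2/\sum_jc_j^2)$. By~\eqref{eq:par} we have $\delta=N^{-1/5}$ and $p^{2D}\ge N^{-1/5}$.

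\begin{proof}[Proof of Lemma~\ref{lem:random}]
In~\ref{G1} and~\ref{G2} there are $O(N^{kD})$ choices of $\cS$, and we may assume that $\cS$ is non-empty.

For~\ref{G1}, the product vanishes when $z\in\bigcup\cS$. For the other $z$ the products are independent, have mean $1$, and lie in $[0,p^{-D}]$. So a given $\cS$ fails with probability at most $2\exp(-2p^{2D}N)\le2\exp(-N^{4/5})$, and a union bound applies.

For~\ref{G2}, write $J(z,z')$ for the product. By convexity it is enough to show that
\[
\Ex_{z,z'}\big(J(z,z')-1\big)c(z)b(z')\le\delta
\]
for all $b\colon V\to\{0,1\}$ and $c\colon V\to\{-1,1\}$. If $z=z'$, or if one of $z,z'$ lies in $\bigcup\cS$, then $J(z,z')=0$. These pairs contribute $O(1/N)\le\delta/2$. The remaining unordered pairs give independent variables $J(z,z')\in[0,p^{-D}]$ of mean $1$. Their contribution exceeds $\delta/2$ with probability at most $2\exp(-\delta^2p^{2D}N^2/4)\le2\exp(-N^{7/5}/4)$. There are $4^N$ choices of $b$ and $c$, so a union bound applies again.

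It remains to prove~\ref{G3}. A \emph{probe} is a triple $(i,\lambda,b)$, where $i\in[r]$, $\lambda\in\{-1,1\}$, and $b=\prod_{j=1}^kb_j$ for functions $b_j\colon V^k\to\{0,1\}$ with $b_j$ independent of $x_j$. There are at most $2r\cdot2^{kN^{k-1}}$ probes. A probability distribution $\mu$ on probes defines functions
\[
\psi^\mu_j(x):=\Ex_{(i,\lambda,b)\sim\mu}\big[\mathbf{1}_{i=j}\,\lambda\, b(x)\big]\qquad\text{and}\qquad\psi^\mu(x):=\max_{j\in[r]}\psi_j^\mu(x)\,,
\]
all with values in $[-1,1]$. Let $T:=\lceil72(k+1)\delta^{-2}\log N\rceil$. We call $\mu$ \emph{simple} if it is the empirical distribution of a list of $T$ probes.

\begin{claim}\label{cl:simple}
With probability $1-o(1)$ we have $\Ex(\gamma-1)\psi^\mu\le\delta/2$ for every simple $\mu$.
\end{claim}

\begin{proof}
Fix $\mu$. Tuples with a repeated entry contribute at most $k^2/N\le\delta/4$. The rest of the average is a sum over $k$-sets of independent variables of mean zero, each lying in an interval of length at most $k!\,p^{-1}N^{-k}$. This sum exceeds $\delta/4$ with probability at most $\exp(-\Omega(\delta^2p^2N^k))$. The number of simple distributions is $\exp(O(\delta^{-2}N^{k-1}\log N))$. Since $\delta^4p^2N=n^{a-2(k+1)}\ge n$, the claim follows by a union bound.
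\end{proof}

Assume that $\Gamma$ satisfies~\ref{G1} and the conclusion of Claim~\ref{cl:simple}, and fix a colouring. Let $K$ be the compact convex set of all $(f_1,\dots,f_r)$ with $f_i\colon V^k\to[0,1]$ and $\sum_if_i=1$. Suppose that no member of $K$ has $\cut{g_i-f_i}\le\delta$ for all $i$. Then for each member of $K$ some probe has $\lambda\,\Ex(g_i-f_i)b>\delta$. By von Neumann's minimax theorem there is a distribution $\mu$ such that
\[
\sum_{j}\Ex(g_j-f_j)\psi_j^\mu>\delta\qquad\text{for every }(f_1,\dots,f_r)\in K\,.
\]
Choose the member of $K$ which at each $x$ puts all its weight on an index $j$ maximising $\psi^\mu_j(x)$. As $g_j\ge0$ and $\sum_jg_j=\gamma$, we obtain $\Ex(\gamma-1)\psi^\mu>\delta$.

Now let $\mu'$ be the empirical distribution of $T$ independent samples from $\mu$. For each $j$ and $x$, the probability that $|\psi^{\mu'}_j(x)-\psi_j^\mu(x)|>\delta/6$ is at most $2\exp(-T\delta^2/72)\le2N^{-k-1}$. Hence some simple $\mu'$ has $|\psi^{\mu'}-\psi^\mu|\le\delta/6$ everywhere. Since $\Ex|\gamma-1|\le3$, this gives $\Ex(\gamma-1)\psi^{\mu'}>\delta/2$, a contradiction.

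So a suitable member of $K$ exists. The $g_i$ are symmetric and the cut norm is invariant under permuting coordinates, so averaging over these permutations makes the $f_i$ symmetric.
\end{proof}

\section{Inheritance of counts}\label{sec:inherit}

In this section $\Gamma$ is good and $H\in\cH_n$. We begin with a crude upper bound on rooted counts.

\begin{lemma}\label{lem:upper}
Let $S$ and $Q$ be disjoint subsets of $[n]$, and let $\cE$ be a set of edges of $H[S\cup Q]$ which all end in $Q$. If $x$ is a uniformly random extension to $S\cup Q$ of a fixed map $S\to V$, then
\[
\Ex_x\Big[\iota(x)\prod_{e\in\cE}\gamma(x_e)\Big]\le2^{|Q|}\,.
\]
\end{lemma}

\begin{proof}
We use induction on $|Q|$, the case $Q=\emptyset$ being trivial. Let $u$ be the largest element of $Q$. Every edge of $\cE$ containing $u$ ends at $u$, so there are at most $D$ such edges by~\ref{H1}. Fix the values of $x$ away from $u$. We may assume they are distinct, and then the images of the sets $e\setminus\{u\}$ are distinct $(k-1)$-sets. By~\ref{G1}, averaging the weights of these edges over $x_u$ gives at most $2$. Now apply the induction hypothesis to $Q\setminus\{u\}$ and the remaining edges.
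\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inherit}]
Let $y:=t+1$ and $U':=U\setminus[t]$. Since $y\notin U$, every edge active at time $t$ is still active at time $t+1$, and does not contain $y$. Call an edge \emph{new} if it is active at time $t+1$ but not at time $t$. Every new edge contains $y$ and ends in $U'$, so by~\ref{H2} there are at most $kD$ new edges.

Let $x$ be a uniformly random extension of $\phi$ to $[t]\cup U$. For $u\in U'$, let $W_u(x)$ be the product of the weights of the edges which are active at time $t$ and end at $u$. Let $J_u(z,x)$ be the product of the weights of the new edges which end at $u$, when $y$ is sent to $z$. Both depend only on the coordinates of $x$ up to $u$. We have
\[
\Gamma_\phi(w)=\Ex_x\Big[\iota(x)w(x_U)\prod_{u\in U'}W_u\Big]\qquad\text{and}\qquad
\Gamma_{\phi+z}(w)\le\Psi(z):=\Ex_x\Big[\iota(x)w(x_U)\prod_{u\in U'}W_uJ_u\Big]\,,
\]
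where the inequality comes from dropping the requirement that $x$ avoids $z$. If $y$ is not a parent of a vertex of $U$, then there are no new edges and $\Psi(z)=\Gamma_\phi(w)$. This proves the last statement of the lemma.

In general we use the identity $\prod_uJ_u-1=\sum_u(J_u-1)\prod_{u'<u}J_{u'}$ to write $\Psi(z)-\Gamma_\phi(w)=\sum_{u\in U'}\Psi_u(z)$. Fix $u\in U'$, and let $x_{<u}$ and $x_{>u}$ be the parts of $x$ before and after $u$. Put
\[
b(x_{<u},x_u):=W_u\cdot\Ex_{x_{>u}}\Big[\iota(x)w(x_U)\prod_{u'>u}W_{u'}\Big]\,.
\]
This function does not depend on $z$, and it vanishes unless $x_{<u}$ is injective. Let $\ell$ be the number of elements of $U'$ after $u$. By~\ref{H1} and Lemma~\ref{lem:upper} we have $0\le b\le2^\ell p^{-D}$. The product $\prod_{u'<u}J_{u'}$ depends only on $z$ and $x_{<u}$, and is at most $p^{-kD}$. Therefore
\[
|\Psi_u(z)|\le p^{-kD}\,\Ex_{x_{<u}}\Big[\iota(x_{<u})\prod_{u'<u}W_{u'}\cdot\big|\Ex_{x_u}(J_u-1)\,b(x_{<u},x_u)\big|\Big]\,.
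\]
For fixed injective $x_{<u}$ we have $J_u=\prod_{\sigma\in\cS}\gamma(\sigma,z,x_u)$, where $\cS$ consists of the images of $e\setminus\{y,u\}$ for the new edges $e$ ending at $u$. These are at most $D$ distinct sets of size $k-2$. By~\ref{G2}, the average over $z$ of the inner absolute value is at most $2^\ell p^{-D}\delta$. Applying Lemma~\ref{lem:upper} to the at most $m-\ell$ elements of $U'$ before $u$, we get
\[
\Ex_z|\Psi_u(z)|\le2^mp^{-(k+1)D}\delta\,.
\]
Summing over the at most $m$ choices of $u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hered}]
If the process embeds all of $[t]$, let $\Phi_t$ be the link count of $w$ for the restriction of $\phi$ to $[t]$. Otherwise let $\Phi_t:=0$. Then $\Phi_0=\Gamma(w)$. If $t$ is the largest element of $U$ (or $t=0$ if $U$ is empty), then no edge is active at time $t$, and $\Phi_t=w(\phi_U)$.

Condition on a history in which $[t]$ has been embedded, by the map $\phi$, and let $v:=t+1$. Suppose first that $v\in U$. The edges active at time $t$ are those active at time $t+1$ together with those of $E(v)$. Hence
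\[
\Gamma_\phi(w)=\Ex_z\Big[\Gamma_{\phi+z}(w)\prod_{e\in E(v)}\gamma\big(\phi(e\setminus\{v\}),z\big)\Big]\,.
\]
By~\eqref{eq:spread}, the conditional expectation of $\Phi_{t+1}$ is at most $\theta^{-1}\Phi_t$.

Suppose next that $v\notin U$. By~\eqref{eq:spread} and~\ref{H1}, each $z$ is chosen with probability at most $\theta^{-1}p^{-D}/N$. By Lemma~\ref{lem:inherit} and~\eqref{eq:small}, the conditional expectation of $\Phi_{t+1}$ is at most
\[
\Phi_t+m2^m\theta^{-1}p^{-(k+2)D}\delta\le\Phi_t+m2^m\theta^{-1}p\,.
\]
Moreover, it is at most $\Phi_t$ unless $v$ is a parent of a vertex of $U$.

Thus at most $m$ steps multiply $\Ex\Phi_t$ by at most $\theta^{-1}$, at most $dm$ steps add at most $m2^m\theta^{-1}p$, and the other steps do not increase it. The lemma follows.
\end{proof}

\section{Embedding in coloured hypergraphs}\label{sec:embed}

\subsection{Anchors in the dense model}

Let $F$ be a $k$-graph, whose vertices we call \emph{labels}, and let $R$ be a $k$-graph on $V$. A \emph{labelled tuple} is a map $x\colon I\to V$, where $I$ is a set of labels. Suppose that for each label $i$ we have a set $T_i\subseteq V$ of \emph{anchors}. Let $T_i^x:=T_i\cup\{x_i\}$ if $i\in I$, and $T^x_i:=T_i$ otherwise. We say that $x$ is \emph{anchored} if, for every edge $e$ of $F$, every choice of one vertex from each $T_i^x$ with $i\in e$ forms an edge of $R$. In particular, an anchored tuple whose set of labels is an edge of $F$ forms an edge of $R$.

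\begin{lemma}\label{lem:anchor}
Given $F$, $q\ge1$ and $\eps>0$, there is $s$ such that the following holds for every $\alpha>0$ and all sufficiently large $N$. If $R$ is $(F,s,\alpha)$-rich, then there is a choice of anchors with these properties.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} The empty tuple is anchored.
\item\label{A2} Let $i$ be a label and let $x^1,\dots,x^q$ be anchored tuples, not necessarily distinct, which do not use the label $i$. Then there are at least $N^{1-\eps}$ vertices $z$ such that each $x^j$ remains anchored when $z$ is added with label $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s:=\lceil(q\,v(F)+1)/\eps\rceil$. Form each $T_i$ from $s$ uniformly random vertices, with all choices independent. By richness,~\ref{A1} holds with probability at least $\alpha$.

For a tuple $x$ not using the label $i$, let $X_i(x)$ be the set of vertices $z$ with the following property: for each edge $e$ of $F$ containing $i$, the vertex $z$ forms an edge of $R$ with every choice of one vertex from each $T^x_{i'}$ with $i'\in e\setminus\{i\}$. This set is determined by $x$ and the anchors with labels other than $i$. If $x$ is anchored, then $T_i\subseteq X_i(x)$, and adding any $z\in X_i(x)$ with label $i$ gives an anchored tuple.

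Fix $i$ and tuples $x^1,\dots,x^q$ not using $i$, and reveal the anchors with labels other than $i$. If these tuples violate~\ref{A2}, then the revealed set $\bigcap_jX_i(x^j)$ has fewer than $N^{1-\eps}$ elements and contains $T_i$. This has probability at most $N^{-\eps s}$. So~\ref{A2} fails with probability at most $v(F)(N+1)^{q\,v(F)}N^{-\eps s}=O(1/N)$, which is less than $\alpha$ for large $N$.
\end{proof}

\subsection{Proof of the embedding lemma}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Let $q:=2^d$ and $\eps:=1/(20am)$, so that $N^{-\eps}=\theta^{1/2}$. Take $s$ and the anchors from Lemma~\ref{lem:anchor}. Fix $H\in\cH_n$ and a homomorphism from $H$ to $F$. This homomorphism is injective on each face, so we may regard any map from a face of $H$ to $V$ as a labelled tuple.

Let $v\in[n]$, let $x\in V^{P(v)}$ and let $z\in V$. For a face $\sigma$ ending at $v$, write $(x,z)_\sigma$ for the tuple which agrees with $x$ on $\sigma\setminus\{v\}$ and sends $v$ to $z$. Let $c(x,z)$ be $1$ if $(x,z)_\sigma$ is anchored for every face $\sigma$ which ends at $v$ and has size \emph{at most $k-1$}, and $0$ otherwise. Define
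\[
A_v(x):=\Ex_z\Big[c(x,z)\prod_{e\in E(v)}g\big((x,z)_e\big)\Big]\qquad\text{and}\qquad
B_v(x):=\Ex_z\Big[c(x,z)\prod_{e\in E(v)}f\big((x,z)_e\big)\Big]\,.
\]
Call $x$ \emph{valid} if $x_{\sigma\setminus\{v\}}$ is anchored for every face $\sigma$ ending at $v$, of any size. Let $w_v\colon V^{P(v)}\to\{0,1\}$ indicate that $x$ is valid and $A_v(x)<2\theta$.

\begin{claim}\label{cl:bad}
For every $v$ we have $\Gamma(w_v)=O(\theta^{-1}p)$.
\end{claim}

\begin{proof}
Let $x$ be valid. At most $2^d$ faces $\sigma$ end at $v$, and none of the tuples $x_{\sigma\setminus\{v\}}$ uses the label of $v$. By~\ref{A2}, there are at least $\theta^{1/2}N$ vertices $z$ for which all the tuples $(x,z)_\sigma$ are anchored. For such $z$ we have $c(x,z)=1$, and $(x,z)_e$ is an edge of $R$ for each $e\in E(v)$. Hence $B_v(x)\ge\rho^D\theta^{1/2}\ge3\theta$, as $n$ is large. It follows that $w_v\le\theta^{-1}|A_v-B_v|$ everywhere, so it suffices to show that
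\begin{equation}\label{eq:dev}
\Ex_x\Big[\iota(x)\,|A_v(x)-B_v(x)|\prod_{e'\in H[P(v)]}\gamma(x_{e'})\Big]=O(p)\,.
\end{equation}

Replacing $g$ by $f$ on one edge at a time, we write $A_v-B_v=\sum_{e\in E(v)}Z_e$. Here
\[
Z_e(x)=\Ex_z\Big[(g-f)\big((x,z)_e\big)\,c(x,z)\prod_{e''\in E(v)\setminus\{e\}}h_{e''}\big((x,z)_{e''}\big)\Big]\,,
\]
and each $h_{e''}$ is $g$ or $f$. Fix $e$, and let $\lambda(x)\in\{-1,1\}$ satisfy $|Z_e(x)|=\lambda(x)Z_e(x)$. To bound the contribution of $|Z_e|$ to~\eqref{eq:dev}, fix the values of $x$ on $P(v)\setminus e$. We may assume that they are distinct, since otherwise $\iota(x)=0$. We then average over the $k$ remaining variables, namely $z$ and $x_u$ for $u\in e\setminus\{v\}$.

The weights of the edges of $H[P(v)\setminus e]$ are now constants. Apart from $g-f$, each other factor is independent of at least one of the $k$ variables. Indeed, $\lambda(x)$, $\iota(x)$ and the $\gamma(x_{e'})$ do not depend on $z$. The function $c$ is a product of indicators which each involve at most $k-1$ vertices. Each edge $e''\ne e$ misses a vertex of $e$. By~\ref{H3}, at most $kD$ of these factors are weights of edges, each lying in $[0,p^{-1}]$, and the others have absolute value at most $1$. Splitting $\lambda$ into its positive and negative parts and using $\cut{g-f}\le\delta$, we see that the average is at most
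\[
2p^{-kD}\delta\prod_{e'\in H[P(v)\setminus e]}\gamma(x_{e'})\,.
\]
We now average over the values on $P(v)\setminus e$ using Lemma~\ref{lem:upper}, and sum over $e$. The left-hand side of~\eqref{eq:dev} is at most $D2^{d+1}p^{-kD}\delta$, which is $O(p)$ by~\eqref{eq:small}.
\end{proof}

We embed $H$ by the following process. At step $v$, let $x:=\phi_{P(v)}$. If $A_v(x)<2\theta$, we halt. Otherwise let $C_v$ be the set of vertices $z$ such that $c(x,z)=1$ and $(x,z)_e$ is an edge of $G$ for every $e\in E(v)$. We choose $\phi(v)$ uniformly at random from the vertices of $C_v$ which have not yet been used.

If we do not halt at step $v$, then
\[
|C_v|=A_v(x)p^{|E(v)|}N\ge2\theta p^{|E(v)|}N\ge2n\,.
\]
So at least $\theta p^{|E(v)|}N$ vertices of $C_v$ are unused. For $z\in C_v$ the product in~\eqref{eq:spread} equals $p^{-|E(v)|}$. Thus the process is spread.

By construction, the image of every embedded face of size at most $k-1$ is anchored, and by~\ref{A1} so is the empty tuple. Hence $\phi_{P(v)}$ is valid whenever we reach step $v$, and halting at that step implies $w_v(\phi_{P(v)})=1$. By Lemma~\ref{lem:hered} with $U=P(v)$, Claim~\ref{cl:bad} and~\eqref{eq:small}, we halt at step $v$ with probability
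\[
O(\theta^{-m-1}p)=O(n^{-k-1/4})\,.
\]

Finally, let $U\subseteq[n]$ be a $k$-set which is not an edge of $H$, and note that $k\le m$. Let $w\colon V^U\to\{0,1\}$ indicate the edges of $\Gamma$. Since $H[U]$ has no edges, we have $\Gamma(w)=p\,\Ex\gamma\le2p$. By Lemma~\ref{lem:hered}, the process maps $U$ onto an edge of $\Gamma$ with probability $O(n^{-k-1/4})$.

We have considered at most $n+n^k$ events, so with probability $1-O(n^{-1/4})$ none of them occurs. In that case $\phi$ is an injection defined on all of $[n]$. It sends every edge of $H$ to an edge of $G$, and every other $k$-set to a non-edge of $\Gamma$.
\end{proof}

\subsection{Proofs of the theorems}

By Lemma~\ref{lem:random}, in both proofs we may assume that $\Gamma$ is good.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be the complete $k$-graph on $m$ vertices, and let $s$ be given by Lemma~\ref{lem:embed}. A greedy proper colouring of the skeleton shows that every $H\in\cH_n$ has a homomorphism to $F$.

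Given an $r$-colouring of $\Gamma$, take $f_1,\dots,f_r$ from~\ref{G3}. Give each $k$-subset of $V$ a colour $i$ for which $f_i\ge1/r$ on that set, and let $R_1,\dots,R_r$ be the colour classes. By Ramsey's theorem there is a constant $L$ such that any $L$ vertices of $V$ include $ms$ vertices spanning a monochromatic clique. By averaging, at least a $1/\binom{L}{ms}$ proportion of the $ms$-subsets of $V$ span monochromatic cliques. A random map from $ms$ points to $V$ is injective with probability at least $1/2$. So some $R_i$ is $(F,s,\alpha)$-rich with $\alpha:=1/\big(2r\binom{L}{ms}\big)$. Now apply Lemma~\ref{lem:embed} with $\rho=1/r$, $f=f_i$ and $R=R_i$, taking $G$ to be the $i$th colour class of $\Gamma$.
\end{proof}

For the density theorem we need supersaturation, due to Erd\H os and Simonovits~\cite{ES}, in the following form (see~\cite[Section~2]{Keevash}). Given $F$, $s$ and $\xi>0$, there is $\alpha>0$ such that for large $N$ every $k$-graph on $V$ with at least $(\pi(F)+\xi)\binom Nk$ edges is $(F,s,\alpha)$-rich.

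\begin{proof}[Proof of Theorem~\ref{thm:density}]
Apply~\ref{G3} to the colouring whose first two classes are $G$ and $\Gamma\setminus G$, and let $f:=f_1$. Since $|\Ex(g_i-f_i)|\le\delta$ for each $i$, we have $\Ex\gamma\ge1-r\delta$. Hence $\Ex f\ge\pi(F)+3\xi/4$ for large $n$. Let $R$ consist of the $k$-sets on which $f\ge\xi/4$. Then $R$ has at least $(\pi(F)+\xi/3)\binom Nk$ edges. By supersaturation it is $(F,s,\alpha)$-rich for a constant $\alpha>0$, where $s$ is given by Lemma~\ref{lem:embed}. That lemma, with $\rho=\xi/4$, completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

\subsection{The exponent}

For a host which serves a whole family at once, as ours does, the exponents in parts~\ref{cor:deg} and~\ref{cor:graph} of Corollary~\ref{cor:main} are optimal up to a factor depending only on $k$. This follows from the standard counting argument. A host on $N$ vertices contains at most $N^n$ distinct labelled $k$-graphs on $[n]$ as induced subgraphs. There are at least $\prod_{v>d}\binom{v-1}{d}=n^{dn}e^{-O(n)}$ labelled $d$-degenerate graphs, so a host for all of them has $\Omega(n^d)$ vertices. When $k$ divides $n$, unions of $\Delta$ perfect matchings give $n^{(1-1/k)\Delta n}e^{-O(n)}$ labelled $k$-graphs of maximum degree at most $\Delta$, so a host for all of these has $\Omega(n^{(1-1/k)\Delta})$ vertices. These bounds say nothing about $\rind(H;r)$ for an individual $H$.

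For $k\ge3$ and unbounded degrees, we do not know whether the exponent $O_k(d^{k-1})$ can be reduced to $O_k(d)$. A natural host for this would have its edges supported on the cliques of a sparse random graph. We do not have an analogue of~\ref{G3} for such a host.

\subsection{The sparseness condition}

Skeletal degeneracy cannot be replaced by the usual hypergraph degeneracy, which only bounds the number of edges ending at each vertex. Kostochka and R\"odl~\cite{KR} constructed $1$-degenerate $4$-graphs whose ordinary Ramsey numbers are already exponential in a power of the number of vertices.

\end{document}
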